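\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\newcommand{\ba}{\mathbf a}
\newcommand{\ab}{\bar{\mathbf a}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\clt}{\mathscr C}
\newcommand{\X}{\mathcal X}
\newcommand{\En}{\mathcal E}
\newcommand{\Bf}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Rs}{\mathcal R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1: #2.}}
\DeclareMathOperator{\tr}{tr}
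\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The maximal order of homogenization on percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how accurately an equation with constant coefficients can describe the mean solution of an elliptic problem on the supercritical percolation cluster of $\Zd$. For every $d\ge2$ and every supercritical i.i.d.\ law of conductances in $\{0\}\cup[\Lambda^{-1},1]$, the inverse of the averaged Green operator has a kernel asymptotic to a homogeneous function of degree $-3d-2$. This function is nonzero unless the conductances are deterministic. For data of wavelength $1/\lambda$, the best possible relative error is therefore of order $\lambda^{2d}\log(1/\lambda)$. When all bonds are open, this proves the Bourgain--Spencer conjecture for i.i.d.\ conductances of arbitrary contrast, and shows that its exponent is sharp.
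\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}
The goal of this paper is to find how much of an elliptic problem on a percolation cluster can be captured by an equation with constant coefficients. The algorithm of Gu \cite{Gu} uses the homogenized Laplacian as a coarse operator, and returns to the cluster at every iteration to correct it. For one sample some correction is unavoidable, since the solution is random. For the mean solution one may instead try to improve the coarse operator by adding terms of higher order. We find the exact order at which this stops working.

Let $d\ge2$ and $\Lambda\ge1$. The bonds $e$ of $\Zd$ carry i.i.d.\ conductances $\ba(e)\in\{0\}\cup[\Lambda^{-1},1]$, and we assume that $\pp:=\mathbb P[\ba(e)>0]$ exceeds the percolation threshold $\pp_c(d)$. Let $\clt$ be the infinite cluster. To compare functions on $\clt$ with functions on $\Zd$, we let $Ju(x)$ be the average of $u$ over the points of $\clt$ closest to $x$ in Euclidean distance. The adjoint $J^*$ carries a charge from $x$ to these points. If $\pp=1$, then $J$ is the identity. For a deterministic $f=\nabla^*F$ with $F\in\ell^2$, we consider the finite-energy solution of
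\begin{equation}\label{eq:main}
Lu:=-\nabla\cdot\ba\nabla u=J^*f\qquad\text{on }\clt ,
\end{equation}
which is defined up to a constant. The map $f\mapsto\E[Ju]$ is a Fourier multiplier $\bar G(\xi)$, comparable to $|\xi|^{-2}$ on $[-\pi,\pi]^d$ (Lemma~\ref{lem:apriori}). The mean solution thus solves exactly the equation
\[
\bar L\,\E[Ju]=f,\qquad\text{where }\bar L(\xi):=1/\bar G(\xi).
\]
The operator $\bar L$ is translation invariant but not local. We denote its convolution kernel by $\mathsf k$, and the unit sphere of $\mathbb R^d$ by $\Sp$.

\begin{theorem}[Main theorem]\label{thm:main}
For every $d\ge2$, $\Lambda\geq 1$ and $\pp>\pp_c(d)$, the following holds.
\begin{enumerate}
\item[(i)] There is a polynomial $\kappa$ such that, as $|x|\to\infty$,
\[
\mathsf k(x)=\kappa(x/|x|)\,|x|^{-3d-2}+O(|x|^{-3d-2-1/30}).
\]
\item[(ii)] There are an even polynomial $P(\xi)=\ab|\xi|^2+\cdots$ of degree at most $2d$ with $\ab>0$, a homogeneous polynomial $\Pi$ of degree $2d+2$, and a continuous homogeneous function $H$ of degree $2d+2$ such that, as $\xi\to0$,
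\[
\bar L(\xi)=P(\xi)+\Pi(\xi)\log\frac1{|\xi|}+H(\xi)+O(|\xi|^{2d+2+1/30}).
\]
\item[(iii)] If $\ba(e)$ is not deterministic, then $\int_\Sp\kappa<0$ and $\Pi\ne0$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Maximal order of homogenization]\label{cor:main}
Let $\lambda$ be small, let $\hat f$ be supported in $\{|\xi|\le\lambda\}$, and let $\bar u$ solve $P(-i\nabla)\bar u=f$ with the same frequency support. Then
\[
\|\nabla(\E[Ju]-\bar u)\|_{\ell^2}\le C\lambda^{2d}\log(1/\lambda)\,\|\nabla\bar u\|_{\ell^2}.
\]
If $\ba(e)$ is not deterministic, no polynomial in place of $P$ gives such a bound with a factor $o(\lambda^{2d}\log(1/\lambda))$.
\end{corollary}

We add three comments.
\begin{itemize}
\item The contrast is not assumed to be small, nor $\pp$ to be close to $1$. The theorem covers Bernoulli percolation in the whole supercritical phase.
\item By the classical homogenization theorem, $\ab$ is the effective conductance. Given $P$, the iteration $-\ab\Delta\bar u_{j+1}=f-(P(-i\nabla)+\ab\Delta)\bar u_j$ gains a factor $O(\lambda^2)$ per step. Hence $d$ Poisson solves with constant coefficients reach the optimal accuracy.
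\item The result concerns the whole lattice. We do not treat boundary conditions, nor the dependence of the constants on $\pp$.
\end{itemize}

\subsection{Previous work}
For uniformly elliptic equations, the quantitative theory (see \cite{GO,AKM}) describes a single solution up to errors of relative order about $\lambda^{d/2}$, which is the size of its fluctuations. On the percolation cluster, Armstrong and Dario \cite{AD} proved large-scale regularity, Dario \cite{Dario} obtained optimal corrector bounds, and Dario and Gu \cite{DG} homogenized the Green function. The dependence of $\ab$ on $\pp$ is studied in \cite{GZ,GHL}. The numerical solution of one sample is addressed in \cite{Gu}, following \cite{AHKM}, and by general Laplacian solvers such as \cite{JS}.

The study of the averaged operator goes back to an unpublished note of Sigal and to Bourgain \cite{Bourgain}. For an i.i.d.\ perturbation of the identity of small amplitude, with one random variable per site, Bourgain wrote $\bar L=\nabla^*(1+K)\nabla$ and proved $|K(x)|\lesssim|x|^{-2d+\eps}$. Kim and Lemm \cite{KL} improved the exponent to $-3d+\eps$ and conjectured that $-3d$ is optimal. After two derivatives, $-3d$ corresponds to the exponent of Theorem~\ref{thm:main}. These bounds imply that the mean solution can be homogenized to almost order $2d$, four times the order for one sample. The Bourgain--Spencer conjecture, discussed by Duerinckx, Gloria and Lemm \cite{DGL}, asserts that this remains true without the smallness assumption. Duerinckx \cite{Duerinckx} reached almost order $d$ without smallness, in a Gaussian setting, and Duerinckx, Lemm and Pagano \cite{DLP} extended the perturbative method to the continuum. We know of no earlier result beyond order $d$ at arbitrary contrast, and of no result of this type on percolation clusters.

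\subsection{Ideas of proof and additional results}
The series of \cite{Bourgain,KL} is an expansion in the strength of the disorder. We create a small parameter by integrating out, exactly, the scales below a length $R$. This is the block-spin transformation of Gaw\k{e}dzki and Kupiainen \cite{GK} and Ba\l aban \cite{Balaban}, here without a change of lattice. That disorder weakens under coarse-graining is also the principle behind \cite{BK,AKM}. Let $\chi$ be a smooth average at scale $R$ and $\En(u):=\sum_{e\subset\clt}\ba(e)|\nabla u(e)|^2$. We define a random operator $M$ on $\ell^2(\Zd)$ by
\begin{equation}\label{eq:defM}
\br{v,Mv}:=\inf_u\big\{\En(u)+R^{-2}\|\chi Ju-v\|^2\big\}.
\end{equation}
Its inverse is the Green operator of \eqref{eq:main}, smoothed by $\chi$, plus the constant $R^2$. Its off-diagonal entries have size about $R^{-2-d}$, and they fluctuate much less.

\begin{proposition}[Coarse-grained operator]\label{prop:coarse}
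The rows of $M$ sum to zero, and for all $\eps>0$ and $q,N<\infty$,
\[
\|M(x,y)-\E M(x,y)\|_{L^q}\le CR^{-2-3d/2+\eps}(1+|x-y|/R)^{-N}.
\]
\end{proposition}

Thus $M$ is a conductance model of range about $R$ on the full lattice, with relative disorder $R^{-d/2}$. We expand its inverse to a finite order. The terms of second and third order are local, so their symbols are nearly polynomial at frequencies well below $1/R$. The first nonlocal term has order four and size $R^{-2d}$. We take $R=|\xi|^{-9/10}$, so that the fifth order is negligible, and compare consecutive scales. The nonlocal term is the crossing diagram of \cite{KL}. Its vertices are now renormalized and involve a covariance tensor $Q$, which plays the role of the fluctuation tensor of \cite{MO,DGO}. We cannot compute $Q$, but we show that the spherical mean of the diagram has a fixed sign for every $Q$ with the symmetries of the lattice.

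\subsection{Organization of the paper}
Section~\ref{sec:pre} collects notation and known results. Section~\ref{sec:coarse} studies $M$ and proves Proposition~\ref{prop:coarse}. Section~\ref{sec:expansion} justifies the expansion, and Section~\ref{sec:proof} proves the main theorem. Appendix~\ref{sec:app} contains the sign computation.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $B(x,r)$ for Euclidean balls, $\|\cdot\|$ for the $\ell^2$ norm, $\|\cdot\|_D$ for its restriction to a set $D$, and $\|\cdot\|_{L^q}$ for norms in probability. For $e=\{x,x+\mathsf e_i\}$ we set $\nabla u(e)=\nabla_iu(x)=u(x+\mathsf e_i)-u(x)$, and we identify $e$ with $x$ when it is used as a position. We set $D_zv:=v(\cdot+z)-v$. Following a monotone path, $D_z$ is a signed sum of translates of the $\nabla_i$, with $|z_i|$ terms in direction $i$. A convolution operator is identified with its symbol.

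Throughout, $R$ is a large integer, and constants never depend on $R$. For a deterministic $Y$, we write $X\prec Y$ or $X=O_\prec(Y)$ if
\[
\|X\|_{L^q}\le C_{q,\eps}R^\eps\,Y\qquad\text{for all }q<\infty,\ \eps>0 .
\]
A maximum of polynomially many variables $\prec Y$ is again $\prec Y$. We set
\[
\omega(x):=(1+|x|/R)^{-N},
\]
and an estimate containing $\omega$ or $N$ is asserted for every $N$. If $|X_x|\prec Y\omega(x-y)$ and the random radius $\mathcal Y$ has all moments, then the inequalities of H\"older and Markov give
\begin{equation}\label{eq:randomball}
\sum_{x\in B(z,\mathcal Y)}|X_x|\prec Y\omega(z-y).
\end{equation}

\subsection{Geometry and regularity on the cluster}
The following is all that we use about percolation.

\begin{proposition}\label{prop:input}
There is a stationary field $\X(x)\ge2$, with finite moments of all orders, such that almost surely for every $x\in\Zd$:
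\begin{enumerate}
\item[(a)] $B(x,\X(x))$ meets $\clt$. It contains the cluster of $x$ if that cluster is finite, and it contains every $y$ for which $x$ is a closest point of $\clt$.
\item[(b)] If $|x-x'|\le1$, each point of $\clt$ closest to $x$ is joined to each point closest to $x'$ by an open path of length at most $\X(x)$.
\item[(c)] If $\X(x)\le t\le r/2$ and $Lu=0$ in $\clt\cap B(x,r)$, then
\[
\inf_{c\in\mathbb R}\|u-c\|_{\clt\cap B(x,t)}\le C(t/r)^{1+d/2}\|u\|_{\clt\cap B(x,r)} .
\]
\end{enumerate}
\end{proposition}

Items (a) and (b) follow by union bounds from the exponential tails of the distance to $\clt$, of the radius of finite clusters, and of the chemical distance; see \cite[Chapter 8]{Grimmett} and \cite{AP}. Item (c) is the case $k=0$ of the regularity theorem \cite[Theorem 2]{AD}.

By (b) and the Cauchy--Schwarz inequality, $|\nabla Ju(e)|^2$ is at most $C\X(e)$ times the energy of $u$ in $B(e,3\X(e))$. Consequently
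\begin{equation}\label{eq:weighted}
\X(e)^{-d-2}|\nabla Ju(e)|^2\le C\sum_{e'\subset\clt}(1+|e-e'|)^{-d-1}\ba(e')|\nabla u(e')|^2 .
\end{equation}
We define the energy of \eqref{eq:main} by $\G(f):=\sup_u\{2\br{f,Ju}-\En(u)\}$, where $u$ is finitely supported. Summing \eqref{eq:weighted} over $e$ gives
\begin{equation}\label{eq:dual}
\G(\nabla^*F)\le C\sum_e\X(e)^{d+2}|F(e)|^2 .
\end{equation}

\begin{lemma}\label{lem:apriori}
The form $f\mapsto\E\G(f)$ is given by a Fourier multiplier $\bar G$ with $c|\xi|^{-2}\le\bar G(\xi)\le C|\xi|^{-2}$.
\end{lemma}
\begin{proof}
The form is translation invariant, and \eqref{eq:dual} gives the upper bound. The kernel $\mathsf j=\E J$ is a probability measure, and deterministic test functions $v$ give $\E\G(f)\ge2\br{f,\mathsf j*v}-\|\nabla v\|^2$. This proves the lower bound for small $\xi$. Finally $\G(f)\ge\|J^*f\|^2/(4d)$, and $J^*f(x)=f(x)$ whenever $x$ and its neighbors lie in $\clt$. Hence $\bar G\ge c$ everywhere.
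\end{proof}

\subsection{Some standard inequalities}
Let $X$ be a function of the conductances, and let $X^e$ be obtained by resampling $\ba(e)$. For a set $S$ of bonds and $q\ge2$, the inequalities of Burkholder and Minkowski give the Efron--Stein bound
\begin{equation}\label{eq:ES}
\big\|X-\E[X\mid\ba(e),\,e\in S]\big\|_{L^q}^2\le C_q\sum_{e\notin S}\|X-X^e\|_{L^q}^2 .
\end{equation}
The use of such bounds in homogenization goes back to \cite{NS,GO}.

Let $m$ be a symbol on the torus with $|\partial^\alpha m(\xi)|\le C_\alpha A|\xi|^{\beta-|\alpha|}$ for all $\alpha$, where $\beta>-d$. A dyadic decomposition bounds its kernel by $CA|x|^{-d-\beta}$. If $\beta=0$, the Calder\'on--Zygmund theorem in its vector-valued form \cite{BCP} shows that $m$ has norm at most $C_qA$ on $\ell^2(\Zd;L^q)$ for $1<q<\infty$.

Finally, for sup norms on an annulus of size $\lambda$ and $|\alpha|\le n$,
\begin{equation}\label{eq:interp}
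\|\partial^\alpha m\|_\infty\le C\|m\|_\infty^{1-|\alpha|/n}\big(\|\nabla^nm\|_\infty+\lambda^{-n}\|m\|_\infty\big)^{|\alpha|/n}.
\end{equation}

\section{The coarse-grained operator}\label{sec:coarse}

\subsection{Definition and exact identities}
Fix a smooth radial function $\chi_0\ge0$, supported in the unit ball, with $\chi_0(0)>0$. Let $\chi$ be the convolution on $\Zd$ with the probability kernel proportional to $\chi_0(x/R)$. Its symbol is denoted by $\hat\chi$. Set
\[
\Bf(u,\varphi):=\En(u,\varphi)+R^{-2}\br{\chi Ju,\chi J\varphi}.
\]
We write $\Bf(u)=\Bf(u,u)$, and $\Bf(u;D)$ for the part of this sum coming from bonds and sites inside $D$. For any function $w$, the difference $w-\chi w$ is controlled in $\ell^2$ by $R\nabla w$. Hence, if $\X\le\ell$ on the $R$-neighborhood of $D$, and $D'$ is the $(R+3\ell)$-neighborhood of $D$,
\begin{equation}\label{eq:poincare}
\|Ju\|_D^2\le CR^2\ell^{d+2}\Bf(u;D').
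\end{equation}
In particular, the completion of the finitely supported functions under $\Bf$ is a space of functions on $\clt$. For finitely supported $f$, let $\Rs f$ be the element of this space with $\Bf(\Rs f,\varphi)=\br{f,J\varphi}$ for all $\varphi$. The kernel $G_R(x,y):=J\Rs\delta_y(x)$ is symmetric. Put
\[
u_y:=R^{-2}\Rs\chi\delta_y,\qquad Wf(y):=\br{f,Ju_y}.
\]
Minimizing in \eqref{eq:defM} gives $M=R^{-2}-R^{-4}\chi G_R\chi$ and $0\le M\le R^{-2}$. Therefore
\begin{equation}\label{eq:uy}
M(\cdot,y)=R^{-2}(\delta_y-\chi Ju_y),\qquad Lu_y=J^*h_y\quad\text{with }h_y:=\chi M(\cdot,y).
\end{equation}

Define $M^{-1}[f]:=\sup_{v\in\ell^2}\{2\br{f,v}-\br{v,Mv}\}$. We have the two identities
\begin{align}
M^{-1}[f]&=\G(\chi f)+R^2\|f\|^2,\label{eq:id1}\\
\G(f)&=\br{f,G_Rf}+M^{-1}[Wf],\label{eq:id2}
\end{align}
the second one for finitely supported $f$. To obtain \eqref{eq:id1}, insert \eqref{eq:defM} and maximize first over $v$. To obtain \eqref{eq:id2}, write $\En(u)=\inf_v\{\En(u)+R^{-2}\|\chi Ju-v\|^2\}$ in the definition of $\G$ and maximize first over $u$.

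\subsection{Decay and gradient estimates}

\begin{lemma}\label{lem:decay}
Let $f$ be deterministic and supported in $B(y,R)$. Then
\[
\|J\Rs f\|_{B(z,R)}\prec R^2\|f\|\,\omega(z-y).
\]
Moreover, almost surely, a function $u$ of polynomial growth such that $\Bf(u,\varphi)=0$ for all finitely supported $\varphi$ is zero.
\end{lemma}
\begin{proof}
\step{1}{Energy bound} Let $u=\Rs f$. From $\Bf(u)=\br{f,Ju}$ and \eqref{eq:poincare} we get $\Bf(u)^{1/2}\prec R\|f\|$. A second use of \eqref{eq:poincare} gives the estimate without the factor $\omega$.

\step{2}{Caccioppoli iteration} Suppose that $\X\le\ell$ on $B(z,2r)$ and that $\Bf(u,\varphi)=0$ for $\varphi$ supported in $B(z,r)$. Put $b=10(R+\ell)$ and $I(t)=\Bf(u;B(z,t))$. For $t+3b\le r$, test with $\eta u$, where $\eta=1$ on $B(z,t+b)$, $\eta=0$ outside $B(z,t+2b)$, and $|\nabla\eta|\le1/b$.

The terms of $\Bf(u,\eta u)$ located in $B(z,t+b-R-\ell)$ are those of $\Bf(u)$, and the terms outside $B(z,t+2b+R+\ell)$ vanish. In the remaining terms we use $|J(\eta u)|\le J|u|$. By Proposition~\ref{prop:input}(a), $J$ has local norm at most $C\ell^{d/2}$, and $u=Ju$ on $\clt$, so \eqref{eq:poincare} applies. We obtain
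\[
I(t)\le C\ell^{2d+2}\big(I(t+3b)-I(t)\big).
\]
By iteration, $I(t)\le C\exp\big(-c(r-t)/(b\ell^{2d+2})\big)I(r)$.

\step{3}{Conclusion} Let $T=R+|z-y|$ and $\ell=T^\theta$, with $\theta$ small in terms of $N$ and $\eps$. If $|z-y|\le RT^{(2d+4)\theta}$, then $\omega(z-y)\ge cR^{-\eps}$ and Step 1 suffices. Otherwise we apply Step 2 with $r=|z-y|/2$ and $t=b$, and then \eqref{eq:poincare}. This gains a factor $\exp(-cT^\theta)$. The event where $\X\le\ell$ fails on $B(z,2r)$ has probability smaller than any power of $T^{-1}$, and on it we use Step 1 and H\"older's inequality.

For the last assertion, almost surely $\X\le r^\theta$ on $B(z,2r)$ for all large $r$. Letting $r\to\infty$ in Step 2 gives $I(t)=0$ for every $t$, so $u=0$.
\end{proof}

\begin{lemma}\label{lem:gradient}
We have $\sum_yu_y=1$ and
\begin{gather*}
\|Ju_y\|_{B(z,R)}\prec R^{-d/2}\omega(z-y),\qquad |h_y(z)|\prec R^{-2-d}\omega(z-y),\\
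|\nabla Ju_y(e)|\prec R^{-1-d}\omega(e-y).
\end{gather*}
\end{lemma}
\begin{proof}
The first bound is Lemma~\ref{lem:decay}, because $\|\chi\delta_y\|\le CR^{-d/2}$. It implies $|\chi Ju_y(z)|\prec R^{-d}\omega(z-y)$, and hence the second bound. The function $\sum_yu_y-1$ grows at most polynomially and solves the homogeneous equation, so it vanishes.

For the third bound, let $z$ be the base point of $e$ and $\ell=R^\theta$ with $\theta$ small. We may assume that $\X\le\ell$ on $B(z,10R)$, since on the complement the first bound and H\"older's inequality suffice. Let $\mathsf h=\max_{B(z,2R)}|h_y|$ and $r_k=2^{-k}R$ for $0\le k\le K$, where $r_K\in[4\ell,8\ell)$. Let $v_k$ solve $Lv_k=J^*h_y$ in $\clt\cap B(z,r_k)$ and vanish on the rest of $\clt$. Poincar\'e's inequality for $Jv_k$ and \eqref{eq:weighted} give
\[
\|v_k\|\le C\ell^{d+2}r_k^{2+d/2}\,\mathsf h .
\]
We write $u_y=(u_y-v_0)+\sum_{k<K}(v_k-v_{k+1})+v_K$. The first term is harmonic in $B(z,R)$, and $v_k-v_{k+1}$ is harmonic in $B(z,r_{k+1})$. We apply Proposition~\ref{prop:input}(c) with $t=2\ell$ to these terms and bound $v_K$ directly. The oscillation of $u_y$ on $\clt\cap B(z,2\ell)$ is then at most
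\[
C\ell^{C}\big(R^{-1-d/2}\|Ju_y\|_{B(z,R)}+R\,\mathsf h\big).
\]
This oscillation bounds $|\nabla Ju_y(e)|$, and $\theta$ is arbitrarily small.
\end{proof}

By \eqref{eq:uy}, the identity $\sum_yu_y=1$ says that the rows of $M$ sum to zero. Thus $M=\frac12\sum_zD_z^*c_zD_z$, where $c_z(x):=-M(x,x+z)$ satisfies $|c_z(x)|\prec R^{-2-d}\omega(z)$ for $z\neq0$.

\subsection{Fluctuations and localization}
We fix a bond $e$, and mark with a prime the objects obtained after resampling $\ba(e)$.

\begin{lemma}\label{lem:sens}
We have $|G_R'(x,y)-G_R(x,y)|\prec R^4\omega(e-x)\omega(e-y)$ and
\begin{multline}\label{eq:sens}
M'(x,y)-M(x,y)=(\ba'-\ba)(e)\,\nabla u_x(e)\nabla u_y'(e)\,\mathbf 1_{\{e\subset\clt=\clt'\}}\\
+O_\prec\big(R^{-3-2d}\omega(e-x)\omega(e-y)\big).
\end{multline}
\end{lemma}
\begin{proof}
By symmetry we may assume $\clt\subset\clt'$. Either the two clusters are equal, or $\clt'$ is obtained by attaching a finite cluster through $e$. Let $u=\Rs f$ and $u'=\Rs'f'$. Then $Lu=J^*h$ with $h=f-R^{-2}\chi^2Ju$, and likewise for $u'$. Extend $u$ to a function $\tilde u$ on $\clt'$ by its value at the point of attachment.

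We test the equation of $u$ with $u'|_\clt$, and that of $u'$ with $\tilde u$. This is legitimate because $\Bf$ and $\Bf'$ differ in finitely many terms. It gives $\En(u,u')=\br{h,Ju'}$ and $\En'(\tilde u,u')=\br{h',J'\tilde u}$. Also $\br{f',Ju}-\br{f,J'u'}=\br{h',Ju}-\br{h,J'u'}$, since the terms containing $\chi$ cancel. Hence
\[
\br{f,(G_R-G_R')f'}=\big[\En'(\tilde u,u')-\En(u,u')\big]+\br{h',Ju-J'\tilde u}+\br{h,Ju'-J'u'} .
\]
The bracket equals $(\ba'-\ba)(e)\nabla u(e)\nabla u'(e)\mathbf 1_{\{e\subset\clt=\clt'\}}$. By Proposition~\ref{prop:input}(a), the functions $Ju-J'\tilde u$ and $Ju'-J'u'$ are supported in a ball around $e$ whose radius has all moments. After enlarging this ball, they are bounded by the sums over it of $|\nabla Ju|$ and of $|\nabla J'u'|$ respectively.

Taking $f=R^{-2}\chi\delta_x$ and $f'=R^{-2}\chi\delta_y$, Lemma~\ref{lem:gradient} and \eqref{eq:randomball} give \eqref{eq:sens}. Taking $f=\delta_x$ and $f'=\delta_y$, Lemma~\ref{lem:decay} gives $|\nabla Ju|\prec R^2\omega(\cdot-x)$ and $|h|\prec\omega(\cdot-x)$, which yields the first claim.
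\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
By Lemmas~\ref{lem:gradient} and~\ref{lem:sens}, $|M'(x,y)-M(x,y)|\prec R^{-2-2d}\omega(e-x)\omega(e-y)$. It remains to apply \eqref{eq:ES} with $S=\varnothing$.
\end{proof}

We set $M_0:=\E M$ and $\zeta_z:=c_z-\E c_z$, so that
\[
M=M_0+V,\qquad V=\tfrac12\sum_zD_z^*\zeta_zD_z,\qquad|\zeta_z(x)|\prec R^{-2-3d/2}\omega(z).
\]
Since $\sum_y\nabla Ju_y(e)=0$, we also have $\br{W\nabla^*F,v}=\sum_{e,z}F(e)Y_z(e)D_zv(e)$, where $Y_z(e):=\nabla Ju_{e+z}(e)$ satisfies $|Y_z(e)|\prec R^{-1-d}\omega(z)$.

Fix a small $\delta>0$ and put $\rho:=R^{1+\delta}$. For $|z|\le\rho$, let $\tilde\zeta_z(x)$ be the conditional expectation of $\zeta_z(x)$ given the bonds inside $B(x,\rho)$. For $|z|>\rho$, let $\tilde\zeta_z=0$. Define $\tilde Y_z$ in the same way, and let $\tilde V$ be built from $\tilde\zeta$. These fields obey the same bounds as $\zeta$ and $Y$, and they have range of dependence $2\rho$. By \eqref{eq:ES} and Lemma~\ref{lem:sens},
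\begin{equation}\label{eq:loc}
|\zeta_z-\tilde\zeta_z|+|Y_z-\tilde Y_z|\prec R^{-N}\omega(z).
\end{equation}

\section{Expansion around the mean}\label{sec:expansion}

\subsection{The averaged propagator}
For $x\in\mathbb R^d\setminus\{0\}$ and $n=x/|x|$, let
\[
\Gamma(x):=\frac{I-d\,n\otimes n}{|\Sp|\,|x|^d}.
\]
Away from the origin, this is the kernel of the multiplier $\xi\otimes\xi/|\xi|^2$.

\begin{lemma}\label{lem:prop}
We have $c\min(|\xi|^2,R^{-2})\le M_0(\xi)\prec|\xi|^2$ and $|\partial^\alpha M_0|\prec R^{|\alpha|-2}$. The symbol $g:=M_0^{-1}-R^2$ satisfies
\begin{equation}\label{eq:gsymbol}
|\partial^\alpha g(\xi)|\prec|\xi|^{-2-|\alpha|}(1+R|\xi|)^{-N}.
\end{equation}
There is a number $\ab_R$ with $c\le\ab_R\prec1$ such that the kernels obey
\begin{equation}\label{eq:gkernel}
\begin{gathered}
|\nabla_i\nabla_j^*g(x)|\prec(R+|x|)^{-d},\\
|\nabla_i\nabla^*_jg(x)-\ab_R^{-1}\Gamma_{ij}(x)|\prec R|x|^{-d-1}\quad\text{for }|x|\ge R .
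\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
Jensen's inequality, \eqref{eq:id1} and Lemma~\ref{lem:apriori} give $M_0^{-1}\le\hat\chi^2\bar G+R^2\le C|\xi|^{-2}+R^2$. By \eqref{eq:uy}, $M_0=R^{-2}(1-\hat\chi\hat U)$ with $U:=\E Ju_0$. Lemma~\ref{lem:gradient} gives $\sum_x|U(x)|/\omega(x)\prec1$, which yields the bounds on the derivatives of $M_0$. This symbol vanishes at $0$ and has the symmetries of the lattice. Hence $M_0=\ab_R|\xi|^2+O_\prec(R^2|\xi|^4)$, with the corresponding bounds on derivatives.

We have $g=\hat\chi\hat U/M_0$ and $|\partial^\alpha\hat\chi|\le CR^{|\alpha|}(1+R|\xi|)^{-N}$. This proves \eqref{eq:gsymbol} and the first line of \eqref{eq:gkernel}. Let $\psi$ be a smooth even cutoff, equal to $1$ on $\{|\xi|\le1\}$ and supported in $\{|\xi|<2\}$. The symbol of $\nabla_i\nabla_j^*g$ differs from $\psi(R\xi)\xi_i\xi_j/(\ab_R|\xi|^2)$ by a function whose derivatives of order $\alpha$ are $\prec R|\xi|^{1-|\alpha|}$. This gives the second line.
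\end{proof}

\subsection{Expansion to a finite order}
For random functions on $\Zd$ and $q\geq2$, define
\begin{align*}
\|v\|_{1,q}&:=\sup_z(R+|z|)^{-1}\|D_zv\|_{\ell^2(L^q)},\\
\|f\|_{-1,q}&:=\inf\Big\{\sum_z(R+|z|)\|F_z\|_{\ell^2(L^q)}:f=\sum_zD_z^*F_z\Big\}.
\end{align*}
Let $\mathcal H_q$ be the closure of the finitely supported random functions under $\|\cdot\|_{1,q}$. We have $|\E\br{f,v}|\le\|f\|_{-1,2}\|v\|_{1,2}$, and
\begin{gather}
\|Vv\|_{-1,q}\prec R^{-d/2}\|v\|_{1,2q},\qquad\|M_0^{-1}f\|_{1,q}\prec\|f\|_{-1,q},\label{eq:maps}\\
\E M^{-1}[f]\le C\|f\|_{-1,4}^2 .\label{eq:resid}
\end{gather}
The first bound follows from H\"older's inequality and $\sum_z(R+|z|)^2R^{-2-3d/2}\omega(z)\le CR^{-d/2}$. In the same way $\|Mv\|_{-1,q}\prec\|v\|_{1,2q}$, and \eqref{eq:loc} gives $\|(V-\tilde V)v\|_{-1,q}\prec R^{-N}\|v\|_{1,2q}$. For the second bound, $D_zM_0^{-1}D_{z'}^*$ is the sum of $R^2D_zD_{z'}^*$ and of at most $C|z||z'|$ signed translates of the $\nabla_i\nabla_j^*g$. By \eqref{eq:gsymbol}, the latter have norm $\prec1$ on $\ell^2(L^q)$. Moreover $M_0^{-1}f\in\mathcal H_q$, because the kernel of $M_0^{-1}D_z^*$ decays like $|x|^{1-d}$ and can be cut off. Finally, \eqref{eq:resid} follows from \eqref{eq:id1} and \eqref{eq:dual}.

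\begin{proposition}\label{prop:expansion}
For every $k$ there is $q<\infty$ such that, for every random $f$,
\[
\E M^{-1}[f]=\sum_{j<k}(-1)^j\,\E\br{f,M_0^{-1}(\tilde VM_0^{-1})^jf}+O_\prec\big(R^{-kd/2}\|f\|_{-1,q}^2\big).
\]
\end{proposition}
\begin{proof}
Shifting the variable in the supremum that defines $M^{-1}[f]$ gives, for finitely supported $v$,
\[
\E M^{-1}[f]=\E\br{f,v}+\E\br{v,f-Mv}+\E M^{-1}[f-Mv].
\]
By the bounds above, this extends to $v\in\mathcal H_8$. Take $v=\sum_{j<k}(-M_0^{-1}V)^jM_0^{-1}f$, so that $f-Mv=(-VM_0^{-1})^kf$. The first two terms add up to
\[
\sum_{j<2k}(-1)^j\E\br{f,M_0^{-1}(VM_0^{-1})^jf},
\]
and the last term is $\prec R^{-kd}\|f\|^2_{-1,q}$. By \eqref{eq:maps}, we may drop the terms with $j\ge k$ and replace $V$ by $\tilde V$ in the others.
\end{proof}

When we expand these terms in space, all sums with fixed endpoints converge absolutely. Indeed, by \eqref{eq:gkernel},
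\begin{equation}\label{eq:young}
\|D_zM_0^{-1}D_{z'}^*\delta_0\|_{\ell^p}\prec(R+|z|)(R+|z'|)\qquad\text{for every }p>1,
\end{equation}
and Young's inequality shows that $\bigcap_{p>1}\ell^p$ is stable under convolution.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Low frequencies}
Let $\K(n)$ be an even matrix-valued polynomial of degree at most $6$, restricted to $\Sp$. Define
\[
\sigma_\K(\xi):=\frac{(-1)^d}{(2d)!}\int_\Sp(\xi\cdot\K(n)\xi)\,(\xi\cdot n)^{2d}\log\frac1{|\xi\cdot n|}\,dn .
\]
This function is smooth away from $0$. The integral $\int_1^\infty\cos(tr)\,r^{-2d-1}dr$ is the sum of an entire function of $t$ and of $\frac{(-1)^d}{(2d)!}t^{2d}\log\frac1{|t|}$. In polar coordinates this gives
\begin{equation}\label{eq:fourier}
\int_{|y|\ge1}\frac{\xi\cdot\K(y/|y|)\xi}{|y|^{3d}}\,e^{-i\xi\cdot y}\,dy=\sigma_\K(\xi)+\text{an entire function}.
\end{equation}
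Accordingly, away from the origin, the inverse Fourier transform of $-\sigma_\K$ is
\begin{equation}\label{eq:divdiv}
\sum_{i,j}\partial_i\partial_j\big(\K_{ij}(x/|x|)\,|x|^{-3d}\big).
\end{equation}

We now introduce the renormalized vertex and its covariance,
\[
A(x):=\frac12\sum_z\tilde\zeta_z(x)\,z\otimes z,\qquad Q_R:=\sum_x\E[A(0)\otimes A(x)].
\]
The tensor $Q_R$ is a nonnegative form on symmetric matrices. It has the symmetries of the lattice, and $|Q_R|\prec R^{d\delta}$. Let $\sA,\sB$ be independent centered symmetric random matrices with covariance $Q_R$, and set
\[
\K_R(n):=\ab_R^{-3}\,\E\big[\sA\,\Gamma(n)\,\sB\,\Gamma(n)\,\sA\,\Gamma(n)\,\sB\big].
\]

\begin{proposition}\label{prop:low}
Let $\gamma:=2d+2+1/20$. There are $\delta(d)>0$ and $n_0(d)$ such that, for small $\lambda$ and $R=\lceil\lambda^{-9/10}\rceil$, there is a polynomial $p_\lambda$ of degree at most $n_0$ with
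\[
|\bar L-p_\lambda+\sigma_{\K_R}|\le C\lambda^\gamma\qquad\text{a.e.\ on }\{\lambda\le|\xi|\le4\lambda\}.
\]
\end{proposition}
\begin{proof}
Call a function \emph{regular} if, on this annulus, it is within $O(\lambda^\gamma)$ of a polynomial whose degree is bounded in terms of $d$. For small $\delta$ we have $\rho\lambda\le\lambda^{1/11}$. By Taylor's formula, any function whose derivatives of order $\alpha$ are $O(R^{C(d)}\rho^{|\alpha|})$ near $0$ is regular. This applies to $M_0$, to $\hat\chi$, and to trigonometric polynomials of degree $O(\rho)$ and size $O(R^{C(d)})$.

\step{1}{Expansion of the harmonic mean} Let $\bar M:=(\hat\chi^2\bar G+R^2)^{-1}$, and let $S_j$ be the symbol of $\E[\tilde V(M_0^{-1}\tilde V)^{j-1}]$. Then $S_1=0$, and $|S_j|\prec R^{-jd/2}|\xi|^2$ by \eqref{eq:maps}. A deterministic $f$ with frequencies in $\{|\xi|\le1/R\}$ can be written as $\sum_iD^*_{R\mathsf e_i}F_i$ with $R\|F_i\|\le C\||\xi|^{-1}\hat f\|_{L^2}$. So \eqref{eq:id1} and Proposition~\ref{prop:expansion} give, for a.e.\ such frequency,
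\[
\bar M^{-1}=M_0^{-1}+M_0^{-2}(S_2-S_3+S_4)+O_\prec(R^{-5d/2}|\xi|^{-2}).
\]
Put $\Sigma:=S_4-S_2^2/M_0$. We invert this relation and use $2+\frac9{10}\cdot\frac{5d}2>\gamma$. On the annulus, we get
\begin{equation}\label{eq:Mbar}
\bar M=M_0-S_2+S_3-\Sigma+O(\lambda^\gamma).
\end{equation}

\step{2}{The local terms} The kernel of $S_j$ is a sum of terms
\[
2^{-j}\,\E[\tilde\zeta_1\cdots\tilde\zeta_j]\prod_{i<j}\big(D_{z_i}M_0^{-1}D_{z_{i+1}}^*\big)(x_i-x_{i+1}),\qquad\tilde\zeta_i:=\tilde\zeta_{z_i}(x_i),
\]
composed with $D^*_{z_1}$ on the left and $D_{z_j}$ on the right. Join two of the points $x_i$ when they are within distance $2\rho$. The $\tilde\zeta_i$ are centered, so the expectation vanishes if some point is isolated. For $j\le3$ this forces the points to be connected. Hence $S_2$ and $S_3$ are trigonometric polynomials of degree $O(\rho)$, and they are regular.

For $\Sigma$, the expectation is replaced by $\E[\tilde\zeta_1\tilde\zeta_2\tilde\zeta_3\tilde\zeta_4]-\E[\tilde\zeta_1\tilde\zeta_2]\E[\tilde\zeta_3\tilde\zeta_4]$. If $|x_1-x_4|>6\rho$, then $x_1$ and $x_4$ are not connected. Either some point is isolated or the points form two independent pairs. In both cases this difference equals $\E[\tilde\zeta_1\tilde\zeta_3]\,\E[\tilde\zeta_2\tilde\zeta_4]$.

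\step{3}{The crossing term} Write $\Sigma=\sum_{|z|,|z'|\le\rho}D_z^*K_{z,z'}D_{z'}$, where $z=z_1$, $z'=z_4$, and $K_{z,z'}$ is a function of $x=x_1-x_4$. By \eqref{eq:young}, the region $|x|\le20\rho$ gives a regular contribution. For $|x|>20\rho$, the point $x_3$ is within $2\rho$ of $x_1$ and $x_2$ is within $2\rho$ of $x_4$. By \eqref{eq:gkernel}, the $i$th propagator equals
\[
\ab_R^{-1}\,z_i\cdot\Gamma(x)z_{i+1}+O_\prec(\rho^3|x|^{-d-1}).
\]
Keeping only these leading terms gives an even function $K^0_{z,z'}$, homogeneous of degree $-3d$. By the definition of $Q_R$,
\begin{equation}\label{eq:contract}
\sum_{z,z'}(\xi\cdot z)(\xi\cdot z')K^0_{z,z'}(x)=|x|^{-3d}\,\xi\cdot\K_R(x/|x|)\xi .
\end{equation}
There are $O(\rho^{4d})$ choices of $x_2,x_3,z_2,z_3$, and the two covariances contribute $O_\prec(R^{-8-6d})$. Therefore, with $\beta:=R^{-2-2d+C\delta}$ and $C=C(d)$,
\[
|K^0_{z,z'}(x)|\le C\beta|x|^{-3d},\qquad|K_{z,z'}(x)-K^0_{z,z'}(x)|\le C\beta\rho|x|^{-3d-1}.
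\]

We extend $K_{z,z'}$ to $\mathbb R^d$ as a constant on unit cubes. The last estimate remains true, and the Fourier transform is multiplied by an analytic function equal to $1+O(|\xi|^2)$ near $0$. The transform of $(K_{z,z'}-K^0_{z,z'})\mathbf 1_{\{|x|>20\rho\}}$ differs from its Taylor polynomial of degree $2d$ by at most
\[
C\beta\rho\int_{|x|>\rho}|x|^{-3d-1}\min\big((\lambda|x|)^{2d+1},(\lambda|x|)^{2d}\big)\,dx\le C\beta\rho\lambda^{2d+1}\log(1/\lambda).
\]
The transform of $K^0_{z,z'}\mathbf 1_{\{|x|>20\rho\}}$ is computed as in \eqref{eq:fourier}. It is a regular function plus a logarithmic part of size $O(\beta\lambda^{2d}\log(1/\lambda))$.

The symbol of $D_z^*D_{z'}$ is $(\xi\cdot z)(\xi\cdot z')+O(\rho^3\lambda^3)$. We use this approximation only on the logarithmic part, since the product of this symbol with the other parts is regular up to the Taylor error above. After summing over $z$ and $z'$, the total error is at most
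\[
C\rho^{2d+2}\lambda^2\cdot\beta\rho\lambda^{2d+1}\log(1/\lambda)\le C\lambda^{2d+2+1/10-C\delta},
\]
which is $O(\lambda^\gamma)$ for small $\delta$. By \eqref{eq:contract}, the function $\Sigma-\sigma_{\K_R}$ is regular.

\step{4}{Return to $\bar L$} By \eqref{eq:Mbar}, $\bar M+\sigma_{\K_R}$ is regular. On the annulus we have $R^2\bar M=O(\lambda^{1/6})$, $\hat\chi^2-1=O(\lambda^{1/6})$ and $\sigma_{\K_R}=O(\lambda^{2d+2-C\delta})$. We have
\[
\bar L=\hat\chi^2\bar M\sum_{j\ge0}(R^2\bar M)^j,
\]
and a bounded number of terms of this series gives precision $\lambda^\gamma$. Every product containing $\sigma_{\K_R}$, other than $-\sigma_{\K_R}$ itself, gains a factor $\lambda^{1/6}$ and is $O(\lambda^\gamma)$. Hence $\bar L+\sigma_{\K_R}$ is regular.
\end{proof}

\subsection{Smoothness away from the origin}
This part is needed only to pass from the symbol to the kernel.

\begin{proposition}\label{prop:high}
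The symbol $\bar L$ is smooth on the torus minus the origin, and $|\partial^\alpha\bar L(\xi)|\le C|\xi|^{2-|\alpha|-\eps}$ for all $\alpha$ and $\eps>0$.
\end{proposition}
\begin{proof}
Let $\Theta(\xi):=\sum_i|e^{i\xi_i}-1|^2\,\bar G(\xi)$, which is bounded above and below. Here $\delta>0$ is arbitrary.

\step{1}{Approximation by trigonometric polynomials} We claim that for every $k$ there are trigonometric polynomials $T_R$, of degree at most $C_k\rho$, such that
\begin{equation}\label{eq:trig}
|T_R|\le C_kR^{d+3},\qquad|\Theta-T_R|\le C_kR^{-k}\quad\text{a.e.\ on }\{|\xi|\ge C_k/R\}.
\end{equation}
We apply \eqref{eq:id2} with $f=\nabla_i^*F$ and sum the resulting symbols over $i$. The kernel of $\E G_R$ is $\prec R^2\omega$, so it can be truncated at distance $\rho$. For the second term of \eqref{eq:id2}, we have $\|W\nabla_i^*F\|_{-1,q}\prec\|F\|$. We use Proposition~\ref{prop:expansion} to order $k+1$, and replace $Y$ by $\tilde Y$. Up to an error $O(R^{-k})$, we are left with kernels of the form
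\[
\sum\E\big[\tilde Y_{z_0}(x_0)\,\tilde\zeta_{z_1}(x_1)\cdots\tilde\zeta_{z_j}(x_j)\,\tilde Y_{z_{j+1}}(x_{j+1})\big]\prod_{l=0}^j\big(D_{z_l}M_0^{-1}D^*_{z_{l+1}}\big)(x_l-x_{l+1}),
\]
where $j\le k$ and the sum runs over all variables except $x_0$ and $x_{j+1}$.

Split each $M_0^{-1}$ into a long line $\psi(R\xi)M_0^{-1}$ and a short line $(1-\psi(R\xi))M_0^{-1}$. By \eqref{eq:gsymbol}, the kernel of a short line is $R^2\delta_0+O_\prec(R^{2-d}\omega)$. We may truncate it at distance $\rho$, with an error $O(R^{-N})$ in operator norm. Both kinds of line satisfy \eqref{eq:young}.

Next, expand the expectation as a sum, over partitions of the vertices, of products of joint cumulants. Each cumulant is translation invariant, and vanishes unless its points are within $C_k\rho$ of each other. By \eqref{eq:young}, the kernel of each resulting term has $\ell^2$ norm $\prec1$, even with absolute values inside the sum. In a given term, join two vertices if they are in the same block or are the ends of a short line.

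If the first and last vertices are connected, the kernel is supported in a ball of radius $C_k\rho$, and we include the term in $T_R$. Otherwise, fix the positions relative to $x_0$ of the vertices connected to the first one, and fix the positions of all other vertices. The summand then depends on $x_0$ only through a product of at most $k+1$ long lines. Its Fourier transform in $x_0$ is supported in $\{|\xi|\le2(k+1)/R\}$, and so is that of the sum. Such terms vanish on the set in \eqref{eq:trig}, which proves the claim.

\step{2}{Interpolation} On an annulus of size $\lambda$, write $\Theta=T_{R_0}+\sum_R(T_{2R}-T_R)$, where $R$ runs over dyadic multiples of an integer $R_0\asymp C_k/\lambda$. Bernstein's inequality gives $|\partial^\alpha T_R|\le CR^{d+3}\rho^{|\alpha|}$. Hence \eqref{eq:interp}, with $n=2|\alpha|$, gives
\[
|\partial^\alpha(T_{2R}-T_R)|\le CR^{(d+3-k)/2}\rho^{|\alpha|}.
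\]
This is summable for $k$ large. So $\Theta$ is smooth on the annulus and $|\partial^\alpha\Theta|\le C\lambda^{-d-3-(1+\delta)|\alpha|}$. We interpolate again, between this bound at a high order and $\Theta\le C$. Since $\delta$ is arbitrary, we get $|\partial^\alpha\Theta|\le C\lambda^{-|\alpha|-\eps}$. The proposition follows because $\Theta\ge c$.
\end{proof}

\subsection{Non-degeneracy of the vertex}
The next bound follows the idea of Wehr \cite{Wehr} of projecting on single conductances.

\begin{proposition}\label{prop:variance}
If $\ba(e)$ is not deterministic, there is $c>0$ such that $Q_R(I,I)\ge c$ for all large $R$.
\end{proposition}
\begin{proof}
\step{1}{Projection} We have $Q_R(I,I)=\sum_x\Cov(\tr A(0),\tr A(x))$. Apply Bessel's inequality to the sum of $\tr A(x)$ over a large box and to the orthogonal family $\ba(e)-\E\ba(e)$. Dividing by the volume gives
\[
Q_R(I,I)\ge\frac1{\Var\ba}\sum_{j=1}^d\mathsf c_j^2,\qquad\mathsf c_j:=\sum_x\Cov(\tr A(x),\ba(e_j)),\quad e_j:=\{0,\mathsf e_j\}.
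\]
Fix $e=e_j$ and use the notation of Lemma~\ref{lem:sens}. By that lemma, removing the localization changes $\mathsf c_j$ by $O(R^{-N})$. Since the rows of $M'-M$ sum to zero, we get $\mathsf c_j=\frac12\E[(\ba'-\ba)(e)\Delta]+O(R^{-N})$, where
\[
\Delta:=-\frac12\sum_{x,y}|x-y|^2(M'-M)(x,y)=\sum_{x,y}(x\cdot y)\,(M'-M)(x,y).
\]
Let $\phi_i:=\sum_yy_iu_y$. Then \eqref{eq:sens} yields
\[
\Delta=(\ba'-\ba)(e)\sum_i\nabla\phi_i(e)\nabla\phi_i'(e)\,\mathbf 1_{\{e\subset\clt=\clt'\}}+O_\prec(R^{-1}).
\]

\step{2}{Sign of the main term} On the event $\{e\subset\clt=\clt'\}$, we have $\Bf(u_y-u_y',\varphi)=(\ba'-\ba)(e)\nabla u_y'(e)\nabla\varphi(e)$. Hence $\nabla\phi_i(e)=t\,\nabla\phi_i'(e)$, with
\[
t=1+(\ba'-\ba)(e)\,\mathsf r,\qquad\mathsf r:=\sup_\varphi\frac{|\nabla\varphi(e)|^2}{\Bf(\varphi)}\le\frac1{\ba(e)}.
\]
So $t\ge0$ in all cases, and $t\le\Lambda$ if $e$ is open. Therefore
\[
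\nabla\phi_i(e)\nabla\phi_i'(e)\ge\Lambda^{-1}|\nabla\phi_i(e)|^2\mathbf 1_{\{\ba(e)>0\}}.
\]
Suppose now that $e$ is an open bond of $\clt$ and $\clt'\ne\clt$. Then $e$ is the only link to a finite part of $\clt$. Summing the equation $L\phi_i=J^*\sum_yy_ih_y$ over this part, Lemma~\ref{lem:gradient} and \eqref{eq:randomball} give $|\nabla\phi_i(e)|\prec R^{-1}$. We may thus drop the condition $\clt=\clt'$ in the lower bound, and average over $\ba'(e)$:
\[
\mathsf c_j\ge\frac{\Var\ba}{2\Lambda}\,\E\Big[\sum_i\ba(e_j)|\nabla\phi_i(e_j)|^2\mathbf 1_{\{e_j\subset\clt\}}\Big]-CR^{-1/2}.
\]

\step{3}{Lower bound on the energy} Because $\sum_yu_y=1$, the field $\nabla\phi_i$ is stationary. The kernel $U=\E Ju_0$ is even and has total mass $1$, so $\E J\phi_i(x)=x_i$. By the Cauchy--Schwarz inequality and \eqref{eq:weighted},
\[
1=\big(\E\nabla J\phi_i(e_i)\big)^2\le C\,\E[\X(0)^{d+2}]\sum_j\E\big[\ba(e_j)|\nabla\phi_i(e_j)|^2\mathbf 1_{\{e_j\subset\clt\}}\big].
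\]
Hence $\sum_j\mathsf c_j\ge c$ for large $R$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step{1}{Comparison of scales} Let $\mathcal S$ be the finite-dimensional space spanned by the polynomials of degree at most $n_0$ and the functions $\sigma_\K$. It is the direct sum of spaces $\mathcal S_k$. Here $\mathcal S_k$ consists of the homogeneous polynomials of degree $k$, except that $\mathcal S_{2d+2}$ also contains the $\sigma_\K$. Dilation by $t$ acts on $\mathcal S_k$ as $t^k(1+\mathsf N\log t)$, with $\mathsf N$ nilpotent. The sup norm on $\{1\le|\xi|\le2\}$ is a norm on $\mathcal S$.

Let $\Phi_j\in\mathcal S$ be given by Proposition~\ref{prop:low} for $\lambda=2^{-j}$. Consecutive annuli overlap, so the component of $\Phi_{j+1}-\Phi_j$ in $\mathcal S_k$ has norm at most $Cj2^{-j(\gamma-k)}$. For $k\le2d+2$, the components of $\Phi_j$ converge at this rate. For $k>2d+2$, they are $O(j2^{j(k-\gamma)})$, and contribute $O(j2^{-j\gamma})$ on the $j$th annulus. Thus there are a polynomial $p$ of degree at most $2d+2$ and a matrix $\K$ such that
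\begin{equation}\label{eq:final}
\bar L=p-\sigma_\K+O(|\xi|^{2d+2+1/25}).
\end{equation}
The symbol $\bar L$ has the symmetries of the lattice and is comparable to $|\xi|^2$. So the part $P$ of $p$ of degree less than $2d+2$ has the stated form. This proves (ii), with
\[
\Pi(\xi)=-\frac{(-1)^d}{(2d)!}\int_\Sp(\xi\cdot\K(n)\xi)(\xi\cdot n)^{2d}\,dn .
\]

\step{2}{The kernel} Let $r:=\bar L-\psi\cdot(p-\sigma_\K)$. Proposition~\ref{prop:high} gives $|\partial^\alpha r|\le C|\xi|^{-|\alpha|}$ for all $\alpha$. Interpolating with \eqref{eq:final}, we get $|\partial^\alpha r|\le C|\xi|^{2d+2+1/30-|\alpha|}$. So the kernel of $r$ is $O(|x|^{-3d-2-1/30})$. Up to rapidly decaying terms, the kernel of $\psi\cdot(p-\sigma_\K)$ is \eqref{eq:divdiv}. This proves (i).

\step{3}{The sign} Let $\mathcal I(\K):=\int_\Sp(\tr\K(n)+2d\,n\cdot\K(n)n)\,dn$. Testing \eqref{eq:divdiv} against radial functions gives $\int_\Sp\kappa=(2d+2)\,\mathcal I(\K)$. The spherical mean of $(\xi\otimes\xi)(\xi\cdot n)^{2d}$ in $\xi$ is a positive multiple of $I+2d\,n\otimes n$. So $\int_\Sp\Pi$ is also a nonzero multiple of $\mathcal I(\K)$. In particular $\mathcal I(\K)$ depends only on the element $p-\sigma_\K$ of $\mathcal S$. By Step 1,
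\[
|\mathcal I(\K_R)-\mathcal I(\K)|\le C\lambda^{1/30}\qquad\text{for }\lambda=2^{-j},\ R=\lceil\lambda^{-9/10}\rceil .
\]
If $\ba(e)$ is not deterministic, Lemma~\ref{lem:sign} and Proposition~\ref{prop:variance} give $\mathcal I(\K_R)\le-c\,\ab_R^{-3}\le-c_\eps R^{-\eps}$ for every $\eps>0$. The two bounds are compatible only if $\mathcal I(\K)<0$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Plancherel's theorem, the best constant in the estimate is the supremum of $|P/\bar L-1|$ over $\{|\xi|\le\lambda\}$. The upper bound follows from (ii). If a polynomial differs from $P$ in some degree less than $2d+2$, the corresponding supremum is at least $c\lambda^{2d-1}$. Otherwise it is at least $c\lambda^{2d}\log(1/\lambda)$, because $\Pi\ne0$.
\end{proof}

\appendix
\section{The sign of the crossing term}\label{sec:app}

\begin{lemma}\label{lem:sign}
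Let $\sA,\sB$ be independent centered symmetric random matrices with the same covariance $Q$, invariant under the symmetries of $\Zd$. Let $\Gamma=I-d\,n\otimes n$ and $\K=\E[\sA\Gamma\sB\Gamma\sA\Gamma\sB]$. Writing $\br{\cdot}$ for the average over $n\in\Sp$, we have
\[
\br{\tr\K+2d\,n\cdot\K n}\le-\frac{(d-1)(2d-3)}{d^2}\,Q(I,I)^2 .
\]
\end{lemma}
\begin{proof}
\step{1}{Expansion} We expand $\E\tr[(I+2d\,n\otimes n)\sA\Gamma\sB\Gamma\sA\Gamma\sB]$ according to the number of factors $n\otimes n$. The terms with one factor have total coefficient $2d-3d=-d$, and after averaging over $n$ they cancel the term with none. Put $X=\E[(n\cdot\sA n)\sA]$ and $Z=\E[\sA n\otimes\sA n]$. Two adjacent factors give $-2d^2\tr(XZ)$, and two opposite factors give $-d^2\tr Z^2$. Three factors give $5d^3|Xn|^2$, and four give $-2d^4(n\cdot Xn)^2$. So the left side of the lemma equals $-d^2\mathcal J$, with
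\[
\mathcal J=\big\langle2\tr(XZ)+\tr Z^2-5d|Xn|^2+2d^2(n\cdot Xn)^2\big\rangle .
\]

\step{2}{Use of the symmetries} We can write
\[
Q_{ijkl}=(u-2s)\delta_{ij}\delta_{kl}+s(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+t\,\mathbf 1_{\{i=j=k=l\}} .
\]
With $D=\operatorname{diag}(n_i^2)$, this gives
\[
X=(u-2s)I+2s\,n\otimes n+tD,\qquad Z=sI+(u-s)\,n\otimes n+tD .
\]
Let $\tau_k=\sum_in_i^k$. Then $n\cdot Xn=u+t\tau_4$, $|Xn|^2=u^2+2ut\tau_4+t^2\tau_6$, and
\[
2\tr(XZ)+\tr Z^2=3u^2+(d-1)s(2u-3s)+2ut+4ut\tau_4+3t^2\tau_4 .
\]
With $m=(d+2)(d+4)(d+6)$, the spherical averages are
\[
\br{\tau_4}=\frac3{d+2},\qquad\br{\tau_6}=\frac{15}{(d+2)(d+4)},\qquad\br{\tau_4^2}=\frac{9d+96}m .
\]
Therefore
\[
\frac{\mathcal J}{d-1}=(2d-3)u^2+s(2u-3s)+\frac{4(3d-4)}{d+2}\,ut+\frac{18(d^2+8d-12)}m\,t^2 .
\]

\step{3}{Positivity} The eigenvalues of $Q$ on the identity, on traceless diagonal matrices and on off-diagonal matrices are $d(u-2s)+2s+t$, $2s+t$ and $2s$. Since they are nonnegative,
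\[
(u,s,t)=q_1(1,0,0)+q_2(-1,0,d)+q_3(2,1,-2)\qquad\text{with }q_1,q_2,q_3\ge0,
\]
and $Q(I,I)=d^2q_1$. In these variables $\mathcal J/(d-1)=\sum_{i,j}b_{ij}q_iq_j$, where $b$ is symmetric and
\begin{gather*}
b_{11}=2d-3,\qquad b_{12}=b_{13}=\frac{4d^2-9d+6}{d+2},\\
b_{22}=\frac{d-2}m\,(8d^3+77d^2-138d+72),\qquad b_{23}=\frac{d-2}m\,(8d^3+53d^2-66d+72),\\
b_{33}=\frac{d-2}m\,(8d^3+53d^2-18d-72).
\end{gather*}
All these entries are nonnegative for $d\ge2$. Hence $\mathcal J\ge(d-1)(2d-3)q_1^2$, which is the claim.
\end{proof}

\end{document}
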